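\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Minimality of the blow-up locus of Yang-Mills connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A weak limit of stationary Yang-Mills connections need not be stationary, and neither need its defect measure. We prove that the blow-up locus is nevertheless minimal almost everywhere. In every dimension and for every compact structure group, it is covered up to a null set by countably many smooth submanifolds whose mean curvature vanishes on it to infinite order. In dimension five, outside a closed countable set, every weak limit is smooth and its defect measure consists of geodesics with constant multiplicities. Both results rest on a sharp curvature estimate in necks around minimal submanifolds of codimension four.
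\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a smooth Riemannian manifold with $n\ge5$, put $m=n-4$, and fix a vector bundle over $M$ with compact structure group $G$. Following Tian \cite{Tian}, a connection $A$ is \emph{admissible} if $F_A\in L^2_{\rm loc}$ and $A$ is a smooth solution of the Yang-Mills equation $\delta^AF_A=0$ outside a closed set of locally finite $\cH^m$ measure. It is \emph{stationary} if, in addition, its stress tensor is divergence free in the sense of distributions. Smooth Yang-Mills connections have both properties.

Let $A_k$ be stationary admissible connections with locally bounded energy. Along a subsequence, they converge smoothly modulo gauge to a Yang-Mills connection $A$ outside a closed set $\Sigma$, and
\[
|F_{A_k}|^2dV\rightharpoonup\mu=|F_A|^2dV+\nu,\qquad \nu=\Theta\,\cH^m\lfloor\Sigma .
\]
Here $\Theta$ is the $m$-dimensional density of $\mu$, and $\Sigma=\{\Theta>0\}$. We call $(A,\nu)$ a \emph{weak limit} and $\Sigma$ its \emph{blow-up locus}. Tian \cite{Tian} proved that $\Sigma$ is rectifiable, that is, covered up to a null set by $C^1$ submanifolds. The work of Rivi\`ere \cite{Riviere} and of Naber and Valtorta \cite{NV} identifies $\Theta$, for smooth sequences, with a sum of bubble energies.

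The basic geometric question about $\Sigma$ is whether it is minimal. By Tian's first variation formula, $\nu$ is a stationary varifold exactly when $A$ is stationary. Han, Li and Wen \cite{HLW} recently showed that $A$ can fail to be stationary, following the harmonic map example of Ding, Li and Li \cite{DLL}. In their example $\nu$ is carried by two radii of $B^5$ that meet at an angle. For a general weak limit, the first variation of $\nu$ is only known to be a distribution, and the removable singularity theorem of Tao and Tian \cite{TT} for stationary connections does not apply to $A$.

Much more is known about integral varifolds. Menne \cite{Menne} proved $C^2$ rectifiability when the first variation is a measure. In the stationary case, Brena, De Lellis and Franceschini \cite{BDF} proved $C^\infty$ rectifiability, and the recent preprints \cite{OA1,OA2} prove regularity outside a set of codimension one. These results use integer multiplicity and a bound on the first variation. Neither is available for $\nu$.

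In this paper we show that the blow-up locus is minimal almost everywhere, and to infinite order. No assumption is made on the group, the bubbles or the multiplicity.

\begin{theorem}\label{thm:main}
Let $(A,\nu)$ be a weak limit with blow-up locus $\Sigma$. There are countably many $C^\infty$ embedded $m$-dimensional submanifolds $\Gamma_i$ and compact sets $K_i\subset\Gamma_i\cap\Sigma$ with $\cH^m(\Sigma\setminus\bigcup_iK_i)=0$, such that the following hold for every $p\in K_i$ and every $N\ge1$.
\begin{enumerate}
\item[(i)] The mean curvature of $\Gamma_i$ vanishes to infinite order at $p$.
\item[(ii)] $\dist(q,\Gamma_i)=O(\dist(q,p)^N)$ for $q\in\Sigma$ as $q\to p$.
\item[(iii)] Near $p$, the curvature $F_A$ is bounded on $\{q\ne p:\dist(q,\Gamma_i)\ge\dist(q,p)^N\}$.
\end{enumerate}
\end{theorem}

Call $p\in M$ \emph{regular} if, near $p$, the connection $A$ extends smoothly after a gauge transformation and $\nu=\theta\cH^m\lfloor\Gamma$ for a constant $\theta\ge0$ and a smooth minimal submanifold $\Gamma$. The remaining points form a closed set $\mathcal S\subset\Sigma$. In the dimension considered in \cite{HLW} we obtain more.

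\begin{theorem}\label{thm:five}
If $n=5$, then $\mathcal S$ is at most countable for every weak limit. Thus, outside a closed countable set, $A$ is smooth, $\nu$ is a locally finite sum of geodesic arcs with constant multiplicities, and both are stationary.
\end{theorem}

This is the regularity predicted by Tian's codimension five conjecture \cite{Tian}, here for limits that need not be stationary. The example of \cite{HLW} shows that $\mathcal S$ can be nonempty. The analogous statement for harmonic maps in dimension three is false, by Jiang, Li and Yu \cite{JLY}. For $n\ge6$ we do not settle the conjecture, and Theorem \ref{thm:main} does not assert that almost every point of $\Sigma$ is regular.

We prove Theorem \ref{thm:main} by fitting minimal submanifolds to $\Sigma$ at successive scales, a strategy taken from \cite{BDF}. The new difficulty is that the energy is not confined to $\Sigma$. If the bubbles lie within distance $\epsilon$ of a minimal submanifold, the energy of the background connection can be far larger than the squared height $\epsilon^2$ that has to be measured. We prove in Theorem \ref{thm:neck} that, at distance $\rho$ from the submanifold,
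\[
|F_A|\le C\big(b+\epsilon^2\rho^{-4}\big),
\]
where $b$ measures the background. The stress tensor can then be cut off at $\rho=\epsilon^{1/2}b^{-1/4}$ with an error of only $b\epsilon^2$. The exponent $4$ is that of the standard instanton. In dimension four, estimates of this type are due to R\aa de \cite{Rade} and to Groisser and Parker \cite{GP}. In higher dimensions the linearized equation has solutions of size $\rho^{-3}$, generated by currents flowing along the submanifold. We use stationarity to show that these currents are quadratically small.

\section{Preliminaries}

For a connection with curvature $F$, put $S(X,Y)=2\langle\iota_XF,\iota_YF\rangle$, with norms chosen so that $\operatorname{tr}S=4|F|^2$. The stress tensor is $|F|^2g-S$. After passing to a further subsequence, the tensors $S_{A_k}dV$ converge to a tensor-valued measure, again written $S$, which equals $S_AdV$ outside $\Sigma$. With $T=\mu g-S$ we have
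\begin{equation}\label{eq:T}
S\ge0,\qquad \operatorname{tr}S=4\mu,\qquad \int T:\nabla X=0\quad\text{for all }X\in C_c^\infty(TM).
\end{equation}
From now on $F=F_A$. We work in a relatively compact part of $M$ and use the following standard facts.

\begin{enumerate}
\item[(F1)] \emph{Monotonicity} \cite{Price}. By \eqref{eq:T}, the ratio $\Theta(p,r)=e^{C_gr}\omega_m^{-1}r^{-m}\mu(B_r(p))$ is nondecreasing for small $r$, with limit $\Theta(p)$ as $r\to0$. In particular $\mu(B_r(p))\le\Lambda r^m$ for some $\Lambda$.
\item[(F2)] \emph{Small energy regularity} \cite{Nakajima,TT,SU}. There is $\varepsilon_0>0$ such that a stationary admissible connection with $r^{-m}\int_{B_r}|F|^2\le\varepsilon_0$ is smooth in $B_{r/2}$ after a gauge transformation, with $r^4|F|^2\le Cr^{-m}\int_{B_r}|F|^2$ there. Hence, if $r^{-m}\mu(B_r)<\varepsilon_0$, then $B_{r/2}\cap\Sigma=\emptyset$ and $r^4|F|^2\le Cr^{-m}\mu(B_r)$ on $B_{r/2}$. So $\Theta$ has a positive lower bound on $\Sigma$.
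\item[(F3)] \emph{Rectifiability} \cite{Tian,Preiss}. The set $\Sigma$ is rectifiable. At $\cH^m$-almost every $p\in\Sigma$, the rescalings of $\mu$ converge to $\Theta(p)\cH^m\lfloor T_p\Sigma$. Moreover, at almost every such point,
\[
\mu\big(B_r(p)\cap\{\Theta<\Theta(p)-\eta\}\big)=o(r^m)\quad\text{for every }\eta>0,
\]
because $\Theta$ is approximately continuous and $|F|^2dV$ has $m$-density zero.
\item[(F4)] \emph{Cones.} Suppose $(\mu,S)$ satisfies \eqref{eq:T} on $\R^n$ and $\Theta(0,r)\equiv\theta$. Equality in the monotonicity formula gives $S(\partial_r,\cdot)=0$, and so $\mu$ is homogeneous of degree $m$. If also $\Theta(q)\ge\theta$ for some $q\ne0$, then $\mu$ is homogeneous about $q$ too, hence invariant along $\R q$. For $n=5$ this forces $\mu=\theta\cH^1\lfloor\R q$.
\end{enumerate}

Unless stated otherwise, constants depend only on $n$, $G$ and $\Lambda$. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Write $\cC_s=B^m_s\times B^4_s$, with coordinates $(x^i,y^\alpha)$, and put $\rho=|y|$.

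\begin{definition}
A \emph{$\kappa$-cylinder} is $\cC_4$ with a metric such that $\|g_{IJ}-\delta_{IJ}\|_{C^5}\le\kappa$, the submanifold $\Gamma=\{y=0\}$ is minimal, and $(x,y)$ are Fermi coordinates about $\Gamma$.
\end{definition}

We always take $\kappa$ small. In a $\kappa$-cylinder, $\rho$ is the distance to $\Gamma$ and $\nabla(\rho^2/2)=y^\alpha\partial_\alpha$. The quantities $g_{i\alpha}$, $\partial_\gamma g_{\alpha\beta}$ and $\partial_\alpha\det g$ are $O(\kappa\rho)$; the last bound is where minimality enters. Define the measures
\[
\tau=\sum_iS(dx^i,dx^i),\qquad e=\tau+\rho^2\mu,\qquad \sqrt{e\mu}=(de/d\mu)^{1/2}\mu .
\]
Since $S\ge0$ and $\operatorname{tr}S=4\mu$, we have
\begin{equation}\label{eq:blocks}
\begin{gathered}
|S^i{}_l|\le Ce,\qquad |S^{i\alpha}|\le C\sqrt{e\mu},\qquad T^\alpha{}_\alpha=S^i{}_i=\tau+O(\kappa e),\\
T^i{}_\alpha=-S^{i\alpha}+O(\kappa\sqrt{e\mu}),\qquad T^\alpha{}_i=-S^{i\alpha}+O(\kappa\sqrt{e\mu}).
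\end{gathered}
\end{equation}
Let $X^h$ and $X^v$ be the $x$- and $y$-components of a vector field $X$. The identity $T:\nabla X=T^I{}_J\partial_IX^J+\frac12T^{IJ}X(g_{IJ})$ gives
\begin{equation}\label{eq:var}
T:\nabla X=T^I{}_J\,\partial_IX^J+O\big(\kappa|X^v|\sqrt{e\mu}+\kappa|X^h|\mu\big).
\end{equation}
In particular,
\begin{equation}\label{eq:hess}
T:\nabla^2(\rho^2/2)=\tau+O(\kappa e)\ge\tfrac12\tau-C\kappa\rho^2\mu .
\end{equation}

\begin{lemma}\label{lem:cacc}
If $R\le\ell$ and $B_{2\ell}(x_0)\times B_{2R}\subset\cC_4$, then
\[
\tau\big(B_\ell(x_0)\times B_R\big)\le C\ell^{-2}\int_{B_{2\ell}(x_0)\times B_{2R}}\rho^2d\mu+C\mu\big(B_{2\ell}(x_0)\times\{R\le\rho\le2R\}\big).
\]
\end{lemma}
\begin{proof}
Take $X=\phi(x)^2\chi(\rho/R)\,y^\alpha\partial_\alpha$ in \eqref{eq:T}, where $\phi$ is a cut-off between $B_\ell(x_0)$ and $B_{2\ell}(x_0)$. The main term is bounded below by \eqref{eq:hess}. The derivative of $\phi$ contributes at most $C\int\phi|\nabla\phi|\chi\rho\sqrt{e\mu}$, which is absorbed by Young's inequality. The derivative of $\chi$ gives the last term.
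\end{proof}

\begin{lemma}\label{lem:remove}
If $\Sigma\subset\Gamma$ and $F$ is bounded in a $\kappa$-cylinder, then all points of the cylinder are regular.
\end{lemma}
\begin{proof}
The stress tensor of $A$ is bounded and divergence free outside a submanifold of codimension four. A cut-off argument shows that $A$ is stationary, so it extends smoothly by (F2). Therefore $T\lfloor\Gamma$ is divergence free. Testing it with $\phi\,y^\alpha\partial_\alpha$ gives $\tau\lfloor\Gamma=0$, so $S\lfloor\Gamma$ has only normal components. Testing with fields $X^i(x)\partial_i$ then gives $\int\operatorname{div}_\Gamma X\,d\nu=0$. Thus $\nu$ is a constant multiple of $\cH^m\lfloor\Gamma$.
\end{proof}

\section{Curvature decay in necks}

In this section we prove the curvature estimate. Put $\gamma=1/(3n)$. The small constants $\varepsilon_1$ and $\kappa_0$, which depend only on $n$ and $G$, are fixed in the proof of Lemma \ref{lem:rough}.

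\begin{definition}
Let $\rho$ be the distance to a submanifold $\Gamma$. A weak limit has \emph{height at most $\epsilon$} over $\Gamma$ in a set $U$ if $\Sigma\cap U\subset\{\rho<\epsilon\}$ and $\rho^2|F|\le\varepsilon_1$ on $U\cap\{\rho\ge\epsilon\}$.
\end{definition}

\begin{theorem}\label{thm:neck}
Suppose that a weak limit has height at most $\epsilon\le1$ in a $\kappa_0$-cylinder, and put
\[
b=\epsilon^\gamma+\sup_{\cC_{7/2}\cap\{\rho\ge\epsilon\}}\rho^4|F|\le2 .
\]
Then $|F|\le C(b+\epsilon^2\rho^{-4})$ on $\cC_3\cap\{\rho\ge\epsilon\}$.
\end{theorem}

We first obtain the correct background term with a small rate of decay. The use of the refined Kato inequality for this purpose goes back to \cite{Rade} and, in higher dimensions, to \cite{SU}.

\begin{lemma}\label{lem:rough}
Under the assumptions of Theorem \ref{thm:neck}, $|F|\le C(b+\epsilon^\gamma\rho^{-2-\gamma})$ on $\cC_{13/4}\cap\{\rho\ge\epsilon\}$.
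\end{lemma}
\begin{proof}
Since $\gamma\le1/(n-2)$, the Bochner formula and the refined Kato inequality \cite{SU,Vieira} show that $v=|F|^{1-\gamma}$ satisfies $\Delta v\ge-C_0(|F|+\kappa_0)v$ where $F\neq0$.

Suppose that $W=W(\rho)>0$ and $V=-\Delta W$ satisfy
\begin{equation}\label{eq:barrier}
2C_0(|F|+\kappa_0)W\le V,\qquad W+|W'|\le C\rho V\qquad\text{on }\cC_s\cap\{\rho\ge\epsilon\}.
\end{equation}
We claim that on a smaller cylinder
\begin{equation}\label{eq:maxp}
\frac vW\le C\max\Big\{\sup_{\cC_s\cap\{\rho=\epsilon\}}\frac vW,\ \sup_{\cC_s\cap\{\rho\ge\epsilon\}}\frac{\rho^4v}W\Big\}.
\end{equation}
Let $0\le\phi\le1$ be a cut-off supported in $\cC_s$. At a positive maximum of $\phi^8v/W$ with $\rho>\epsilon$,
\[
-\frac{vV}{2W}\le\Delta v\le\frac{\phi^8v}{W}\,\Delta(W\phi^{-8})\le\frac{vV}W\Big(-1+\frac{C\rho}{\phi^2}\Big).
\]
So $\phi^2\le C\rho$ at that point, which proves \eqref{eq:maxp}.

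Recall that $\Delta W=W''+(3+O(\kappa_0))W'/\rho$. First take $s=4$ and $W=\rho^{-1/4}+\epsilon^\gamma\rho^{\gamma-2}$. Then $V\ge c\rho^{-2}W$, so \eqref{eq:barrier} holds if $\varepsilon_1$ and $\kappa_0$ are small. By \eqref{eq:maxp},
\[
|F|\le C\varepsilon_1\big(\rho^{-1/2}+\epsilon^\gamma\rho^{-2-\gamma}\big)\quad\text{on }\cC_{7/2}\cap\{\rho\ge\epsilon\},
\]
with $C$ independent of $\varepsilon_1$. Next take $s=7/2$ and
\[
W=b^{1-\gamma}\big(5-\rho+(\epsilon/\rho)^\gamma\big)+\epsilon^\gamma\rho^{\gamma-2}.
\]
Now $V\ge c(\rho^{-1}+\epsilon^\gamma\rho^{-2-\gamma})W$ and $|W'|\le C\rho V$. After decreasing $\varepsilon_1$ and $\kappa_0$, the previous estimate gives \eqref{eq:barrier}. Since $\rho^4v\le Cb^{1-\gamma}$, we conclude that $v\le CW$, which implies the lemma.
\end{proof}

The next lemma doubles the rate of decay.

\begin{lemma}\label{lem:double}
Let $0<k<2$, $k\ne1$, and $k'=\min(2k,2)$. Suppose that in a $\kappa_0$-cylinder $\Sigma\subset\{\rho<\epsilon\}$ and $|F|\le K\rho^{-2}(\epsilon/\rho)^k$ for $\rho\ge\epsilon$. If $\epsilon$ is small in terms of $k$ and $K$, then
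\[
|F|\le C_{k,K}\big(\epsilon^k+\rho^{-2}(\epsilon/\rho)^{k'}\big)\quad\text{on }\cC_1\cap\{\rho\ge\epsilon\}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1. Two integral bounds.} For $\epsilon\le r\le4$ we have
\begin{equation}\label{eq:int}
\int_{\epsilon\le|y|\le r}\rho^{-2}(\epsilon/\rho)^{2k}dy\le Cr^2(\epsilon/r)^{k'}.
\end{equation}
Also $\mu(B_{2t}(x_0)\times B_\epsilon)\le Ct^m$ for $t\ge\epsilon$. Lemma \ref{lem:cacc} with $R=\ell=t$ therefore gives
\begin{equation}\label{eq:tilt}
\tau\big(B_t(x_0)\times B_t\big)\le Ct^m(\epsilon/t)^{k'}\qquad(\epsilon\le t\le\tfrac12,\ |x_0|\le3).
\end{equation}
Outside $\Sigma$ write $\tau=u^2dV$, so that $u^2=2\sum_i|\iota_{\nabla x^i}F|^2$.

\emph{Step 2. The currents.} On the sphere $\{x=0,\ \rho=3\}$ the curvature is $O(\epsilon^k)$, so there is a gauge on it with $|A|\le C\epsilon^k$ \cite{Uhlenbeck}. Extend this gauge by parallel transport, first along rays in $x$ and then inward along rays in $y$. Integrating the curvature along these rays gives
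\[
|A|\le C\rho^{-1}(\epsilon/\rho)^k\quad\text{on }\cC_3\cap\{\rho\ge\epsilon\}.
\]
In this gauge $\omega=(1-\chi(\rho/\epsilon))F$ is a smooth $\mathfrak g$-valued $2$-form on all of $\cC_3$. The Yang-Mills equation and the Bianchi identity give, with $d$ and $d^*$ the ordinary operators,
\begin{equation}\label{eq:current}
|d\omega|+|d^*\omega|\le C\rho^{-3}(\epsilon/\rho)^{2k},\qquad
|\langle d^*\omega,dx^i\rangle|\le C\rho^{-1}(\epsilon/\rho)^k\,u .
\end{equation}
For the second bound, note that both the cut-off term and the commutator term in $\langle d^*\omega,dx^i\rangle$ contain the curvature only through $\iota_{\nabla x^i}F$.

\emph{Step 3. A representation formula.} Fix $p\in\cC_1$ with $r=\rho(p)\ge8\epsilon$; for smaller $r$ there is nothing to prove. Put $\ell(q)=|q-p|$. For a unit $2$-covector $\xi$ at $p$, let $\mathcal G$ be a local Green form of the Hodge Laplacian with source $\xi\delta_p$, so that $|\nabla^j\mathcal G|\le C\ell^{2-n-j}$ for $j\le2$. Let $\phi$ be a cut-off supported in $\cC_2$ and equal to $1$ on $\cC_{3/2}$. Put $\sigma_1=d^*(\phi\mathcal G)$ and $\sigma_2=*\,d(\phi\mathcal G)$. Integration by parts, applied to each component of $\omega$, gives
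\begin{equation}\label{eq:rep}
|\langle F(p),\xi\rangle|\le C\int_{\cC_2}|\omega|+\Big|\int\langle d^*\omega,\sigma_1\rangle\Big|+\Big|\int d\omega\wedge\sigma_2\Big| .
\end{equation}
The last two integrals do not change if we subtract compactly supported exact forms from $\sigma_1$ and $\sigma_2$. We use this freedom to remove their normal components along $\Gamma$. If a form $\sigma$ has the value $\sum\sigma_{IJ}(x)\,dx^I\wedge dy^J$ at $y=0$, with multi-indices $I$ and $J$, put
\[
\hat\sigma=\sum_{J\ne\emptyset}\frac{\sigma_{IJ}(x)}{|J|}\,\iota_{y^\alpha\partial_\alpha}(dx^I\wedge dy^J),\qquad
\sigma'=\sigma-d\big(\chi(4\rho/r)\hat\sigma\big).
\]
By Cartan's formula, $d\hat\sigma$ agrees along $\Gamma$ with the terms of $\sigma$ that have $J\ne\emptyset$. The form $\sigma_2$ has degree $m+1$, so all of its terms are of this kind. Hence $|\sigma_1'|+|\sigma_2'|\le C\ell^{1-n}$ everywhere, and on $\{\rho\le r/4\}$ we have
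\[
\sigma_1'=\sum_iO(\ell^{1-n})\,dx^i+O(\rho\ell^{-n}),\qquad \sigma_2'=O(\rho\ell^{-n}).
\]

\emph{Step 4. The estimate.} The first term in \eqref{eq:rep} is at most $C\epsilon^k$, because $k<2$. By \eqref{eq:current}, the other two are bounded by $C(I_1+I_2+I_3)$, where
\[
I_1=\int_{\epsilon\le\rho\le r/4}\frac{(\epsilon/\rho)^k\,u}{\rho\,\ell^{n-1}},\qquad
I_2=\int_{\epsilon\le\rho\le r/4}\frac{(\epsilon/\rho)^{2k}}{\rho^2\ell^{n}},\qquad
I_3=\int_{\rho\ge r/4}\frac{(\epsilon/\rho)^{2k}}{\rho^3\ell^{n-1}},
\]
all taken over $\cC_2$. Integrating first in $x$ gives $I_3\le Cr^{-2}(\epsilon/r)^{2k}$ and, by \eqref{eq:int}, $I_2\le Cr^{-2}(\epsilon/r)^{k'}$. For $I_1$, consider the region where $t\le\ell\le2t$, for dyadic $t\ge r/4$. By Cauchy--Schwarz, \eqref{eq:int} and \eqref{eq:tilt}, it contributes at most
\[
Ct^{1-n}\big(t^m(\epsilon/t)^{k'}\big)^{1/2}\big(t^mr^2(\epsilon/r)^{k'}\big)^{1/2}\le Ct^{-3}r\,(\epsilon/r)^{k'}.
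\]
Summing over $t$ gives $I_1\le Cr^{-2}(\epsilon/r)^{k'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neck}]
We may assume that $\epsilon$ is small, since otherwise the conclusion follows from $\rho^2|F|\le\varepsilon_1$. Suppose that
\begin{equation}\label{eq:stage}
|F|\le C(b+\epsilon^k\rho^{-2-k})\quad\text{on }\cC_s\cap\{\rho\ge\epsilon\}
\end{equation}
for some $s>3$ and some $k\in[\gamma,2)$ with $k\ne1$. Define $\rho_0$ by $b=\epsilon^k\rho_0^{-2-k}$. Since $\epsilon^\gamma\le b\le2$, we have $c\epsilon^{1/2}\le\rho_0\le1$.

For $\rho\ge c\rho_0$, \eqref{eq:stage} says that $|F|\le Cb$. For $\rho\le\rho_0$, its second term dominates. So we may apply Lemma \ref{lem:double}, after rescaling, to every cylinder of radius $c\rho_0$ centered on $\Gamma$ and contained in $\cC_s$. The term $\epsilon^k$ of that lemma scales back to $C\rho_0^{-2}(\epsilon/\rho_0)^k=Cb$. We obtain \eqref{eq:stage} with $k'$ in place of $k$ on a slightly smaller cylinder.

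Lemma \ref{lem:rough} provides the case $k=\gamma$. None of the numbers $2^i\gamma$ equals $1$, so finitely many steps lead to $k=2$.
\end{proof}

\section{Blow-up of the height}

In this section we study the distribution of energy in the normal directions, magnified by the height.

A \emph{flat sequence} is a sequence of weak limits on $\kappa_j$-cylinders, with a common bound $\Lambda$, such that $g_j\to\delta$ in $C^\infty$, $\kappa_j\to0$, the heights are at most $\epsilon_j\to0$, and $\mu_j\rightharpoonup\theta\cH^m\lfloor\Gamma$ for some $\theta>0$. We omit the index $j$, pass to subsequences freely, and allow constants to depend on a lower bound for $\theta$.

By (F2), the number $b$ of Theorem \ref{thm:neck} tends to zero. Put
\[
R=\epsilon^{1/2}b^{-1/4},\qquad \chi_R=\chi(\rho/R).
\]
Then $R\to0$ and $\epsilon/R\to0$. Theorem \ref{thm:neck} gives $|F|\le Cb$ for $\rho\ge R/4$, and $|F|\le C\epsilon^2\rho^{-4}$ for $\epsilon\le\rho\le8R$. Consequently, inside $\cC_3$, for all balls $B_r(q)$ and all $K\ge1$,
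\begin{gather}
\mu\big(B_r(q)\cap\{R/4\le\rho\le8R\}\big)\le Cr^mb\epsilon^2,\label{eq:shell}\\
\int_{K\epsilon\le\rho\le8R}\rho^2d\mu\le C\epsilon^2K^{-2},\qquad \mu(\{\rho\ge K\epsilon\})\le C(K^{-4}+b^2).\label{eq:tail}
\end{gather}
Lemma \ref{lem:cacc} then yields
\begin{equation}\label{eq:e}
e(B_{5/2}\times B_{2R})\le C\epsilon^2 .
\end{equation}
These three estimates also hold, with $1$ in place of $b$, in any $\kappa_0$-cylinder of small height $\epsilon$.

By \eqref{eq:tail}, the images of $\mu$ under $(x,y)\mapsto(x,y/\epsilon)$ converge on $B_3\times\R^4$ to a measure $\theta\,dx\otimes\lambda_x$, where each $\lambda_x$ is a probability measure on $\R^4$. Moreover, the first and second moments of $\chi_R\mu$ converge. Define
\[
w(x)=\int\zeta\,d\lambda_x(\zeta),\qquad H(x)=\int|\zeta|^2d\lambda_x(\zeta).
\]
Then $|w|^2\le H$ and $\int_{B_3}H\le C$.

\begin{lemma}\label{lem:harm}
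In $B_2$, the function $w$ is harmonic and $H$ is subharmonic.
\end{lemma}
\begin{proof}
Let $\phi\in C_c^\infty(B_2)$. We apply \eqref{eq:T} and \eqref{eq:var} to four vector fields. The errors are controlled by \eqref{eq:blocks} and \eqref{eq:e}, and the derivative of $\chi_R$ by \eqref{eq:shell}.

The fields $\chi_R\phi\,\partial_\alpha$ and $\chi_Ry^\alpha\partial_i\phi\,\partial_i$ give
\[
\int\chi_R\partial_i\phi\,S^{i\alpha}=O(\kappa\epsilon+b\epsilon^2/R)=o(\epsilon),\qquad
\int\chi_Ry^\alpha\Delta\phi\,d\mu=\int\chi_R\partial_i\phi\,S^{i\alpha}+o(\epsilon).
\]
Dividing by $\epsilon$ shows that $\int w\,\Delta\phi=0$.

The fields $\chi_R\phi\,y^\alpha\partial_\alpha$ and $\chi_R\rho^2\partial_i\phi\,\partial_i$ give
\begin{align*}
\int\chi_Ry^\alpha\partial_i\phi\,S^{i\alpha}&=\int\chi_R\phi\,d\tau+O\big((\kappa+b)\epsilon^2\big),\\
\int\chi_R\rho^2\Delta\phi\,d\mu&=2\int\chi_Ry^\alpha\partial_i\phi\,S^{i\alpha}+o(\epsilon^2).
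\end{align*}
Dividing by $\epsilon^2$ shows that $\int H\Delta\phi\ge0$ when $\phi\ge0$.
\end{proof}

The next lemma takes the place of integer multiplicity.

\begin{lemma}\label{lem:atom}
Suppose that $\mu(\cC_3\cap\{\Theta<\theta-\eta\})\to0$ for every $\eta>0$. Then $\lambda_x=\delta_{w(x)}$ for almost every $x\in B_2$.
\end{lemma}
\begin{proof}
Fix $t>0$. Let $\varphi$ be a smooth, radial, nonincreasing mollifier on $\R^m$ of radius $t\epsilon$. For $f\in C_c^\infty(\R^4)$ put
\[
m_f(x)=\int\varphi(x-x')f(y'/\epsilon)\,d\mu(x',y').
\]
By (F1), $m_f$ is bounded in terms of $t$ and $f$. Take $Y\in C_c^\infty(B_{9/4};\R^m)$ with $|Y|\le1$, and test \eqref{eq:T} with $f(y/\epsilon)(\varphi*Y)^i\partial_i$. By \eqref{eq:blocks}, \eqref{eq:var} and \eqref{eq:e},
\[
\Big|\int m_f\operatorname{div}Y\,dx\Big|\le C_{t,f}\big(\epsilon^{-1}e+\epsilon^{-1}\sqrt{e\mu}+\mu\big)(B_{5/2}\times B_R)\le C_{t,f}.
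\]
Thus $m_f$ is bounded in $BV\cap L^\infty$, and so it converges to $\theta\lambda_x(f)$ strongly in $L^2(B_2)$. It follows that, for $\phi\in C_c(B_2)$ and $k\in C_c(\R^4\times\R^4)$,
\begin{equation}\label{eq:pair}
\iint\phi(x)\,(\varphi*\varphi)(x-x')\,k\Big(\frac y\epsilon,\frac{y'}\epsilon\Big)\,d\mu(x',y')\,d\mu(x,y)\longrightarrow\theta^2\int\phi\,(\lambda_x\otimes\lambda_x)(k)\,dx .
\end{equation}
Indeed, for $k=f\otimes f'$ the left side is $\int\phi\,m_fm_{f'}+o(1)$, and sums of such products are dense.

Choose $\phi\ge0$ and $0\le k\le1$, with $k=1$ when $|\zeta|\le K$ and $|\zeta-\zeta'|\le2t$, and $k=0$ when $|\zeta-\zeta'|\ge3t$. The function $\varphi*\varphi$ is radial and nonincreasing. Call its profile $\psi$; it vanishes beyond $2t\epsilon$. If $q=(x,y)$ satisfies $|y|\le K\epsilon$ and $\Theta(q)\ge\theta-\eta$, then the inner integral in \eqref{eq:pair} is at least
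\[
\phi(x)\int\psi(|q-q'|)\,d\mu(q')\ge\phi(x)(\theta-\eta-o(1)),
\]
by monotonicity. Using the hypothesis, and then letting $\eta\to0$ and $K\to\infty$, we find
\[
\int\phi\,(\lambda_x\otimes\lambda_x)\{|\zeta-\zeta'|\le3t\}\,dx\ge\int\phi\,dx .
\]
Since $t$ is arbitrary, almost every $\lambda_x$ is a Dirac mass.
\end{proof}

We now pass from this integral information to a pointwise one. For a point $q$ at distance $\rho>0$ from $\Gamma$, put
\[
\Phi_\Gamma(q)=\rho^{-m}\int\chi\big(4\dist(q,q')/\rho\big)\,d\mu(q').
\]
By (F2), there is $\varepsilon_2>0$ such that $\Phi_\Gamma(q)\le\varepsilon_2$ implies $q\notin\Sigma$ and $\rho^2|F(q)|\le\varepsilon_1$.

\begin{proposition}\label{prop:refit}
Suppose that $\lambda_x=\delta_{w(x)}$ for almost every $x\in B_2$. Then there are minimal graphs $\Gamma'=\{y=f(x)\}$ over $B_{3/2}$, with $f/\epsilon\to w$ smoothly, such that for every $t>0$
\[
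\Phi_{\Gamma'}\to0\quad\text{uniformly on }\cC_1\cap\{\dist(\cdot,\Gamma')\ge t\epsilon\}.
\]
If $w=0$, one can take $\Gamma'=\Gamma$.
\end{proposition}
\begin{proof}
The zero function solves the minimal surface system, and the linearization of this system converges to the Laplacian. The implicit function theorem gives a solution $f$ with boundary values $\epsilon w$ on $\partial B_{3/2}$. Since $w$ is harmonic, $f/\epsilon\to w$ smoothly.

Let $\rho'$ be the distance to $\Gamma'$, so that $|\rho-\rho'|\le C\epsilon$. Where $\rho'\ge R/2$, the conclusion follows from $|F|\le Cb$. For the remaining points put $U=\rho'^2\chi(\rho'/R)$. Applying \eqref{eq:hess} to $\Gamma'$ gives
\begin{equation}\label{eq:U}
T:\nabla^2U\ge-C\big(U+\mathbf 1_{\{R\le\rho'\le2R\}}\big)\mu .
\end{equation}
Fix $q\in\cC_1$, and put $s=\dist(\cdot,q)$ and $\psi(a)=\chi(4a)$. For $r\le1/4$ define
\[
I(r)=r^{-m}\int U\psi(s/r)\,d\mu,\qquad \Psi=\int_s^\infty\psi(a/r)\,a\,da .
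\]
Note that $0\le\Psi\le r^2\psi(s/r)$. Test \eqref{eq:T} with $U\psi(s/r)\,s\nabla s=-U\nabla\Psi$. Since $\operatorname{tr}T=m\mu$, $T(\nabla s,\nabla s)\le\mu$ and $\psi'\le0$, we get
\[
r^{m+1}I'(r)\ge-Cr^{m+2}I(r)-\int T(\nabla U,\nabla\Psi).
\]
Testing \eqref{eq:T} with $\Psi\nabla U$ shows that $-\int T(\nabla U,\nabla\Psi)=\int\Psi\,T:\nabla^2U$. So \eqref{eq:U} and \eqref{eq:shell} give $I'\ge-Cr(I+b\epsilon^2)$. Therefore, for all $r\le1/4$,
\[
I(r)\le C\big(I(1/4)+b\epsilon^2\big)\le C\int_{B_{5/4}\times B_{4R}}|y-f(x)|^2d\mu+Cb\epsilon^2=o(\epsilon^2).
\]
The last step uses the hypothesis and \eqref{eq:tail}, and is uniform in $q$. If $t\epsilon\le\rho'(q)\le R/2$, take $r=\rho'(q)$. Then $I(r)\ge\frac14t^2\epsilon^2\Phi_{\Gamma'}(q)$, and the conclusion follows.
\end{proof}

\section{Minimality to infinite order}

In this section we iterate Proposition \ref{prop:refit}. Fix a point $p\in\Sigma$ with the properties in (F3). Use normal coordinates $(x,y)$ at $p$ in which $T_p\Sigma=\{y=0\}$. A \emph{fit of height $h$ at scale $r$} is a minimal graph $y=f(x)$ over $B_r^m$ over which the weak limit has height at most $h$ in $B_{r/2}(p)$. Put $\varsigma=1/200$.

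\begin{lemma}\label{lem:step}
For every $t>0$ there is $\eta>0$ with the following property. If $r\le\eta$ and $f$ is a fit of height $h\le\eta r$ at scale $r$ with $|\nabla f|\le\eta$, then there is a fit $f'$ of height $th$ at scale $\varsigma r$ with
\[
|f'-f|+r|\nabla f'-\nabla f|\le Ch\quad\text{on }B^m_{\varsigma r}.
\]
The constant $C$ does not depend on $t$.
\end{lemma}
\begin{proof}
Suppose the statement fails for a sequence of fits with $\eta\to0$. Since $p\in\Sigma$, each graph passes within distance $h$ of $p$. Magnify by the factor $100/r$ and take Fermi coordinates centered at the point of the graph nearest to $p$. By interior estimates for the minimal surface system and by (F3), we obtain a flat sequence with $\epsilon=100h/r$ and $\theta=\Theta(p)$ that satisfies the hypothesis of Lemma \ref{lem:atom}. Proposition \ref{prop:refit} then supplies fits of height $th$ at scale $\varsigma r$. The bound for $f'-f$ holds because $w$ is harmonic with $\int|w|^2\le C$. This is a contradiction.
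\end{proof}

\begin{lemma}\label{lem:jet}
For every $k\ge2$ there are a polynomial $P$ of degree at most $k$, radii $r_j=\varsigma^jr_0$, and fits $f_j$ at scale $r_j$ of height $h_j=O(r_j^{k+2})$, such that
\[
|f_j-P|=O(r_j^{k+1})\quad\text{on }B^m_{r_j/2}.
\]
The mean curvature of the graph of $P$ is $O(|x|^{k-1})$, and $|y-P(x)|=O(|q-p|^{k+1})$ for $q=(x,y)\in\Sigma$.
\end{lemma}
\begin{proof}
Take $t=\varsigma^{k+2}$ in Lemma \ref{lem:step}. For small $r_0$, the minimal graph over $B_{r_0}^m$ with zero boundary values exists and has slope $o(1)$. By (F2) and (F3), it is a fit of height $h_0=o(r_0)$.

Apply Lemma \ref{lem:step} repeatedly, with $h_j=t^jh_0$. The slopes change in total by at most $C\sum h_j/r_j\le Ch_0/r_0$. So the hypotheses persist if $r_0$ is small.

The difference $f_{j+1}-f_j$ solves a linear elliptic system with scale-invariant bounds on its coefficients. Hence
\[
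|D^l(f_{j+1}-f_j)|\le C_lh_jr_j^{-l}=O(r_j^{k+2-l})\quad\text{on }B^m_{r_{j+1}/2}.
\]
It follows that $D^{k+1}f_j$ is bounded on $B^m_{r_j/2}$ uniformly in $j$. It also follows that the Taylor polynomials of degree $k$ of $f_j$ at $0$ converge to a polynomial $P$ with the stated rate. The last two assertions hold because each $f_j$ is minimal and has height $h_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Up to a null set, $\Sigma$ is covered by countably many $C^1$ graphs $y=u(x)$ in fixed charts. Consider one of them, and let $Z$ be the set of $x$ with $(x,u(x))\in\Sigma$. For almost every $x\in Z$, the point $(x,u(x))$ is as in (F3), and $T_{(x,u(x))}\Sigma$ is the tangent plane of the graph. Rewriting Lemma \ref{lem:jet} in the fixed chart, we obtain for every $k$ a polynomial $P_x^k$ of degree at most $k$ with
\begin{equation}\label{eq:taylor}
|u(x')-P_x^k(x')|=O(|x'-x|^{k+1})\quad\text{for }x'\in Z .
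\end{equation}
At density points of $Z$ these polynomials are unique. So they are the truncations of one formal power series, which depends measurably on $x$.

By Egorov's theorem, outside a set of arbitrarily small measure we can find a compact set $Z'\subset Z$ with two properties. For each $k$, the constant in \eqref{eq:taylor} and the coefficients of $P_x^k$ are bounded uniformly on $Z'$. Also, $Z$ fills at least half of every sufficiently small ball centered in $Z'$.

If $x,x'\in Z'$ are at small distance $r$, then $P_x^k-P_{x'}^k=O(r^{k+1})$ on half of $B_r(x)$. As this difference is a polynomial of degree at most $k$, its derivatives of order $l$ are $O(r^{k+1-l})$ on $B_r(x)$. Whitney's extension theorem \cite{Whitney} now gives a $C^\infty$ function with these Taylor series on $Z'$. Its graph is one of the submanifolds $\Gamma_i$, and $K_i$ is the part of the graph over $Z'$. Assertions (i) and (ii) follow from Lemma \ref{lem:jet}.

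It remains to prove (iii). Let $p\in K_i$, $s=\dist(\cdot,p)$ and $\rho=\dist(\cdot,\Gamma_i)\le s$. Fix $K=N+6$, and use Lemma \ref{lem:jet} with $k=2K$. Apply Theorem \ref{thm:neck} to the fits $f_j$. The corresponding numbers $b$ tend to zero by (F2) and (F3). We obtain
\[
|F|=o(s^{-2})\quad\text{on }\Omega=\{\rho\ge s^K,\ s>0\}\text{ as }s\to0 .
\]
On $\Omega$ we also have $\Delta|F|\ge-C(1+|F|)|F|$.

For $a\ge3$, the function $W=s^a\rho^{-1}$ satisfies $-\Delta W\ge c\rho^{-2}W$ where $\rho\le s/C_a$. Elsewhere, $\Delta W$ and $s^{-2}W$ are bounded. Hence, near $p$ and for every $\delta>0$,
\[
W_1=s^{-1/2}+s^{K-2}\rho^{-1}+\delta s^{-5/2}\quad\text{satisfies}\quad-\Delta W_1\ge cs^{-2}W_1 ;
\]
here we use $n\ge5$. Apply the maximum principle to $|F|/W_1$ on $\Omega\cap B_{r}(p)$, for a small fixed $r$. This quotient tends to zero at $p$, and it is bounded on the rest of the boundary independently of $\delta$. Letting $\delta\to0$ gives $|F|\le Cs^{-1/2}$ on $\{\rho\ge s^{K-2}\}$.

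Repeat the argument on this smaller set with
\[
W_2=1-s+s^{K-3}\rho^{-1}+\delta s^{-1},\qquad -\Delta W_2\ge cs^{-1}W_2 .
\]
We conclude that $|F|$ is bounded on $\{\rho\ge s^{K-3}\}$ near $p$, which proves (iii).
\end{proof}

\section{Weak limits in dimension five}

In this section $n=5$. The subharmonic function $H$ of Lemma \ref{lem:harm} is now convex, so it vanishes between any two of its zeros. The following proposition is the nonlinear form of this observation.

\begin{proposition}\label{prop:segment}
Let $\theta$ range over a compact subset of $(0,\infty)$. There is $\eta>0$ with the following property. Suppose that $r_0\le\eta$, $0<\dist(p_0,p_1)\le\eta r_0$, and
\begin{equation}\label{eq:pinch}
\theta\le\Theta(p)\le\Theta(p,r_0)\le\theta+\eta\quad\text{for }p=p_0,p_1 .
\end{equation}
Then the open geodesic segment from $p_0$ to $p_1$ consists of regular points, and $\nu$ has multiplicity at least $3\theta/4$ along it.
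\end{proposition}
\begin{proof}
Consider a sequence of such pairs with $\eta\to0$, along which $\theta$ converges. It suffices to prove the conclusion for a subsequence. Rescale so that $\dist(p_0,p_1)=1$. Take Fermi coordinates along the geodesic $\Gamma$ through the two points, with $p_0=(0,0)$ and $p_1=(1,0)$. By (F4), $\mu\rightharpoonup\theta\cH^1\lfloor\Gamma$. Define
\[
\ell=\min(x,1-x),\qquad \mathcal R=\{0<\rho\le\ell\},\qquad
\Psi=\big(\min(\Phi_\Gamma,\varepsilon_2)-\varepsilon_2/2\big)_+,
\]
and put
\[
\mathcal N=\sup_{\mathcal R}\ \Psi\,\rho\,\ell^{-1/4}.
\]
Since $\Phi_\Gamma\to0$ locally uniformly away from $\Gamma$, we have $\mathcal N\to0$. In $\mathcal R$ we have $\Phi_\Gamma<\varepsilon_2$ whenever $\rho>2\mathcal N\ell^{1/4}/\varepsilon_2$. Thus, in a cylinder of radius $s/100$ centered at a point of $\Gamma$ with $\ell=s$, the rescaled height is at most $C\epsilon(s)$, where
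\begin{equation}\label{eq:whitney}
\epsilon(s)=\mathcal Ns^{-3/4}.
\end{equation}

We claim that $\mathcal N=0$ eventually. Suppose not, and choose $q\in\mathcal R$ with $\Psi\rho\ell^{-1/4}\ge\mathcal N/2$ at $q$. By symmetry we may assume that $s_0=\ell(q)=x(q)$. Put $\epsilon=\epsilon(s_0)$. Then $\rho(q)\ge c\epsilon s_0$ and $\Psi(q)\ge\epsilon/2$.

\emph{Step 1. We have $\epsilon\to0$.} Otherwise $s_0\to0$, and $\rho(q)/s_0$ and $\Psi(q)$ stay bounded away from zero. Magnify by $1/s_0$ about $p_0$. By \eqref{eq:pinch} and (F4), the limit measure is homogeneous, so $\Psi(4q)/\Psi(q)\to1$. The value of $\Psi\rho\ell^{-1/4}$ at $4q\in\mathcal R$ is then at least $(4^{3/4}-o(1))\mathcal N/2$. This exceeds $\mathcal N$, a contradiction.

\emph{Step 2. After magnification by $1/s_0$ about $p_0$, the measures converge to $\theta\cH^1\lfloor\Gamma$.} This is clear unless $s_0\to0$. In that case the limit is homogeneous, with density $\theta$ at the origin. By (F4), it suffices to show that the positive half-axis carries multiplicity at least $\theta$.

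Fix $0\le\phi\in C_c^\infty(\frac12,1)$ with integral one. For $s=2^is_0\le\frac12$ put
\[
R_s=s\sqrt{\epsilon(s)},\qquad m(s)=\int s^{-1}\phi(x/s)\,\chi(\rho/R_s)\,d\mu .
\]
We compare $m(s)$ with $m(2s)$, using \eqref{eq:shell} and \eqref{eq:e} at scale $s$ with $1$ in place of $b$. Replacing $R_{2s}$ by $R_s$ costs $C\epsilon(s)^2$. The difference of the two weights in $x$ is the derivative of a bounded function $Y$ supported in $[s/2,2s]$. Test \eqref{eq:T} with $\chi(\rho/R_s)Y\partial_x$. The term $S^1{}_1$ contributes $C\epsilon(s)^2$, and the derivative of the cut-off contributes $C\epsilon(s)^{3/2}$. The metric contributes $o(1)s^2$, because $g-\delta$ vanishes to second order along a geodesic. Thus
\[
|m(s)-m(2s)|\le C\epsilon(s)^{3/2}+o(1)s^2 .
\]
By \eqref{eq:whitney}, the sum of these errors is at most $C\epsilon^{3/2}+o(1)$. At the largest scale, $m(s)\to\theta$ by \eqref{eq:tail}. Hence $m(s_0)\to\theta$. Since $R_{s_0}/s_0\to0$, this mass lies on the axis in the limit, as required.

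\emph{Step 3. Convexity.} In the magnified picture, the segment converges to an interval $J$, which is either bounded or equal to $(0,\infty)$. Write $\ell(x)$ for the distance from $x$ to the endpoints of $J$. By Step 2 and \eqref{eq:whitney}, the cylinders of radius $\ell(x)/100$ about a point $x\in J$ form, after rescaling, a flat sequence. Their heights before rescaling are at most $C\epsilon\,\ell(x)^{1/4}$.

Dividing the normal variable by $\epsilon$, we obtain limits $\lambda_x$ and $H$ on all of $J$. The function $H\ge0$ is convex by Lemma \ref{lem:harm}. Its average over the interval of radius $\ell(x)/100$ about $x$ is at most $C\ell(x)^{1/2}$, and so $H\le C\ell^{1/2}$. A nonnegative convex function with this bound vanishes identically.

Thus $\lambda_x=\delta_0$. Proposition \ref{prop:refit} applies with $\Gamma'=\Gamma$. Together with Step 2, which covers the case where $\rho(q)/s_0$ does not tend to zero, it gives $\Phi_\Gamma(q)\to0$. This contradicts $\Psi(q)>0$ and proves the claim.

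Once $\mathcal N=0$, the height near the open segment is at most $\epsilon$ for every $\epsilon>0$. Letting $\epsilon\to0$ in Theorem \ref{thm:neck} shows that $F$ is locally bounded there. By Lemma \ref{lem:remove}, the segment is regular and has constant multiplicity. Near the midpoint, the bound on $F$ is uniform along the sequence. Since $\mu\rightharpoonup\theta\cH^1\lfloor\Gamma$, the multiplicity tends to $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
It suffices to work in a compact subset of $M$. There the values of $\Theta$ on $\Sigma$ lie in the interior of a compact interval of $(0,\infty)$. Take $\eta$ from Proposition \ref{prop:segment} for this interval, decreased so that $\eta\le\theta/10$ for all $\theta$ in it.

For rational $\theta$ and rational $r_0\le\eta$, let $\mathcal S(\theta,r_0)$ be the set of points of $\mathcal S$ that satisfy \eqref{eq:pinch}. These countably many sets cover $\mathcal S$. We show that each of them is discrete.

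Fix $p\in\mathcal S(\theta,r_0)$. Any other point of this set within distance $\eta r_0$ of $p$ is joined to $p$ by a regular open segment of multiplicity at least $3\theta/4$. Three such segments in different directions would give $\Theta(p)\ge9\theta/8>\theta+\eta$. So at most two directions occur. Each direction contains at most one such point, since the nearer of two would be regular. Hence $\mathcal S(\theta,r_0)$ is discrete, and $\mathcal S$ is countable.
\end{proof}

\end{document}
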